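\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\eps{\varepsilon}
\def\d{{\,{\rm d}}}
\def\bE{\mathbb E} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\bz{\mathbf z}
\def\cE{\mathcal E} \def\cG{\mathcal G} \def\cK{\mathcal K}
\def\cL{\mathcal L} \def\cR{\mathcal R} \def\cU{\mathcal U}
\def\cV{\mathcal V} \def\cZ{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Representing forms by an irrational form]{Representing quadratic forms by an irrational quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D75, 11E10, 11H55, 11P21}
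\keywords{Diophantine inequalities, representation of forms by forms, Davenport--Lewis conjecture, geometry of numbers}

\begin{abstract}
Let $A$ be a positive definite real quadratic form in $n$ variables, not proportional to a rational form. We show that if $n \ge 4m+1$ then $A$ represents, to any prescribed accuracy, every reduced positive definite real form $B$ in $m$ variables whose minimum is large enough, and we count the representations asymptotically. This extends the Davenport--Lewis conjecture from numbers to forms, and is a real counterpart of the theorem of Hsia, Kitaoka and Kneser. If the eigenvalues of $B$ are comparable then the asymptotic formula holds for $n \ge 2m+3$, and can fail for $n=2m+2$. With $2m+3$ variables we also obtain a quantitative version of a theorem of Borel and Prasad on indefinite forms.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

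Davenport and Lewis \cite{DL1972} conjectured that an irrational positive definite quadratic form in at least five variables takes, at integer points, values arbitrarily close to every sufficiently large real number. Bentkus and G\"otze \cite{BG1999} proved this for nine or more variables, and G\"otze \cite{Got2004} proved it in full. In the arithmetic theory of quadratic forms, representing numbers is the first case of the problem of representing one form by another. We take up the latter problem for irrational forms.

Let $A$ be a nondegenerate real symmetric $n \times n$ matrix. We call $A$ \emph{irrational} if it is not a real multiple of a rational matrix, and we write $A[X] = X^TAX$. Fix $\eta > 0$. For a real symmetric $m \times m$ matrix $B = (b_{ij})$, we study the solutions $X \in \bZ^{n \times m}$ of
\begin{equation} \label{main}
|A[X] - B|_\infty < \eta,
\end{equation}
where $|\cdot|_\infty$ is the largest absolute value of an entry. In other words, we seek $m$ lattice vectors whose Gram matrix is almost $B$. Every positive definite form is equivalent over $\bZ$ to one that is reduced in the sense of Minkowski. If $B$ is reduced then $b_{11}$ is its minimum on nonzero integer vectors, and
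\begin{equation} \label{reduced}
b_{11} \le \cdots \le b_{mm}, \qquad b_{11} \cdots b_{mm} \ll_m \det B
\end{equation}
(see \cite[Chapter 12]{Cas1978}). We use no other property of reduced forms.

\begin{thm} \label{exist}
Let $A$ be positive definite and irrational, and let $n \ge 4m+1$. Then \eqref{main} has an integral solution for every reduced positive definite $B$ whose minimum is sufficiently large in terms of $A$ and $\eta$.
\end{thm}

No restriction is placed on the relative sizes of $b_{11}, \ldots, b_{mm}$. We can count the solutions in the same generality. When $A$ and $B$ are positive definite, let $N(B)$ be the number of integral solutions of \eqref{main}. The volume heuristic predicts that $N(B)$ is close to
\[
V(B) = (2\eta)^{m(m+1)/2} (\det A)^{-m/2} (\det B)^{(n-m-1)/2} \prod_{j=0}^{m-1} c_{n-j},
\qquad c_d = \frac{\pi^{d/2}}{\Gamma(d/2)}.
\]

\begin{thm} \label{uniform}
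Let $A$ be positive definite and irrational, and let $n \ge 4m+1$. Then $N(B) \sim V(B)$ as $b_{11} \to \infty$, uniformly over reduced positive definite $B$.
\end{thm}

About half as many variables are needed if $B$ has bounded eccentricity.

\begin{thm} \label{balanced}
Let $A$ be positive definite and irrational, let $n \ge 2m+3$, and fix $C \ge 1$. Then $N(B) \sim V(B)$ as $T \to \infty$, uniformly over those $B$ whose eigenvalues lie in $[T,CT]$.
\end{thm}

In particular, an irrational lattice of dimension $2m+3$ contains an almost congruent copy of every large real dilate of a given $m$-simplex. The number of variables in Theorem \ref{balanced} is best possible for every $m$.

\begin{thm} \label{sharp}
Let $n = 2m+2$. Then there is an irrational positive definite $A$, and a sequence of matrices $B$ with eigenvalues in $[T,2T]$ and $T \to \infty$, such that $N(B)/V(B) \to \infty$.
\end{thm}

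We deduce Theorem \ref{balanced} from a result that holds in every signature.

\begin{thm} \label{general}
Let $A$ be nondegenerate and irrational, and let $n \ge 2m+3$. Let $w \ge 0$ be a smooth, compactly supported function on $\bR^{n \times m}$. Then the image of the measure $w(X) \d X$ under $X \mapsto A[X]$ has a bounded continuous density $\varrho$ with respect to $\prod_{i \le j} \d b_{ij}$, and
\[
\sum_{\substack{X \in \bZ^{n \times m} \\ |A[X]-B|_\infty < \eta}} w(X/P) = \bigl( (2\eta)^{m(m+1)/2} \varrho(B/P^2) + o(1) \bigr) P^{m(n-m-1)}
\]
as $P \to \infty$, uniformly in $B$.
\end{thm}

For fixed $B$ the leading constant is a multiple of $\varrho(0)$. It is positive if $w(X) > 0$ for some real $X$ of rank $m$ with $A[X] = 0$, since $X \mapsto A[X]$ is a submersion at such a point.

It is instructive to compare these statements with the theory of integral forms. Hsia, Kitaoka and Kneser \cite{HKK1978} showed that a positive definite integral form in $n \ge 2m+3$ variables represents every locally represented $m$-ary form of large minimum. Raghavan \cite{Rag1959} had obtained an asymptotic formula, with the same number of variables, when the successive minima of $B$ are comparable. Ergodic methods now allow far fewer variables, subject to mild arithmetic conditions \cite{EV2008, ELMW2025}. These arguments depend on modular forms or on $p$-adic orthogonal groups, and an irrational form has neither. Dietmann and Harvey \cite{DiH2013} treated the integral problem by the circle method, but the number of variables they require grows with the disparity between the successive minima of $B$.

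For irrational positive definite forms, the case $m=1$ of Theorem \ref{uniform} is G\"otze's theorem, with the same five variables. When $m \ge 2$, the closest earlier result is M\"uller's theorem \cite{Mul2008} on systems of $r$ quadratic inequalities, in which every form in the real pencil must have rank greater than $8r$. For \eqref{main} this means $n > 4m(m+1)$, and the variables must all be of comparable size. Theorems \ref{balanced} and \ref{general} replace this quadratic bound by $2m+3$. To our knowledge, the conclusion of Theorem \ref{exist} was not previously known for any $m \ge 2$, however large $n$ is. We do not know whether $2m+3$ variables suffice in Theorems \ref{exist} and \ref{uniform}.

For indefinite irrational $A$ with $n \ge 3$ and $m<n$, Borel and Prasad \cite{BP1992} proved that \eqref{main} has an integral solution whenever it has a real one, extending Margulis's solution \cite{Mar1987} of the Oppenheim conjecture. When $m=1$ the solutions were counted by Eskin, Margulis and Mozes \cite{EMM1998}, and effectively for $n \ge 5$ by Buterus, G\"otze, Hille and Margulis \cite{BGHM2022}. Theorem \ref{general} counts them for all $m$.

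Our framework is the Davenport--Heilbronn method \cite{DH1946}, with irrationality entering through a compactness argument of the kind used by Bentkus and G\"otze \cite{BG1999} and by Freeman \cite{Fre2002}. As in \cite{Got2004, BGHM2022}, we bound quadratic exponential sums by the number of short vectors in an auxiliary lattice, which we call its height. Lemma \ref{mean} is an $\eps$-free mean value estimate for heights, in which the frequency is a symmetric matrix and the lattice is arbitrary. It extends an estimate of \cite{BGHM2022} for scalar frequencies. We prove it with an $\eps$-loss by the method of Eskin, Margulis and Mozes \cite[\S 5]{EMM1998}, and then remove the loss using a version for heights of the multiplicative inequality in \cite{BG1999}. This is enough for Theorem \ref{general}.

For Theorem \ref{uniform} we choose the columns of $X$ one at a time, from shortest to longest. Each chosen column confines the later ones to a thin slab, and we have to solve one quadratic inequality in the intersection of these slabs. The main point is that the required mean value estimate is inherited at each step. Cutting by a typical new column costs the equivalent of four variables (Lemma \ref{cut}), while passing from one scale to the next costs nothing, no matter how far apart the scales are (Lemma \ref{scale}).

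Heights are introduced in \S \ref{prelim}, and their mean values are estimated in \S \ref{MV}. We adapt these estimates to slabs in \S \ref{slabs}. Theorem \ref{uniform}, which contains Theorem \ref{exist}, is proved in \S \ref{AF}. Theorems \ref{general} and \ref{balanced} follow in \S \ref{comparable}, and Theorem \ref{sharp} in \S \ref{few}.

We write $e(t) = e^{2\pi i t}$. The symbol $|\cdot|$ denotes a Euclidean norm, $\|\cdot\|$ is the operator norm, and $\cL^*$ is the lattice dual to $\cL$. Implied constants may depend on dimensions, exponents, fixed weight functions, $A$ and $\eta$. They never depend on $B$ or on a variable lattice.

\section{Preliminary estimates}
\label{prelim}

Let $\Delta$ be a lattice of full rank in a Euclidean space of dimension $D$. Its \emph{height} $H(\Delta)$ is the number of its points in the closed unit ball. If $\cK$ is a symmetric convex body and $t \ge 1$, then any translate of $t\cK$ is covered by $O(t^D)$ translates of $\frac12 \cK$, and so contains $O(t^D \#(\Delta \cap \cK))$ points of $\Delta$. Hence passing to a comparable norm changes the height by a bounded factor, and
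\begin{equation} \label{schwartz}
\sum_{v \in \Delta} |\phi(v)| \ll_\phi H(\Delta)
\end{equation}
for any Schwartz function $\phi$. For symmetric convex bodies $\cK_1$ and $\cK_2$ we have
\begin{equation} \label{submod}
\#(\Delta \cap \cK_1) \, \#(\Delta \cap \cK_2) \ll \#(\Delta \cap (\cK_1+\cK_2)) \, \#(\Delta \cap \cK_1 \cap \cK_2),
\end{equation}
because if $v_1+v_2 = v_1'+v_2'$ with $v_i, v_i' \in \cK_i$ then $v_1 - v_1' \in 2(\cK_1 \cap \cK_2)$. We also need two standard facts about subgroups $\Gamma, \Gamma'$ of $\Delta$, namely
\begin{equation} \label{mink}
H(\Delta) \asymp \max_{\Gamma} \, (\covol \Gamma)^{-1}
\end{equation}
and
\begin{equation} \label{covol}
\covol(\Gamma \cap \Gamma') \covol(\Gamma + \Gamma') \le \covol (\Gamma) \covol (\Gamma').
\end{equation}
Here the covolume of a subgroup is taken in its real span, and the zero subgroup has covolume $1$. By Minkowski's second theorem, both sides of \eqref{mink} have the order of the product of the reciprocals of those successive minima that are less than $1$. For \eqref{covol}, see \cite[Lemma 5.6]{EMM1998}.

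Weyl differencing connects heights with exponential sums.

\begin{lemma} \label{weyl}
Let $w$ be a Schwartz function on $\bR^D$. Let $\cL \subset \bR^D$ be a lattice, let $\Phi$ be a symmetric linear map, and let $\mu, \xi \in \bR^D$. Then
\[
\Bigl| \sum_{x \in \cL + \mu} w(x) e\bigl(\tfrac12 \ip{\Phi x}{x} + \ip{\xi}{x}\bigr) \Bigr|^2
\ll_w \frac{\# \{ (x,y) \in \cL \times \cL^* : |x|^2 + |y - \Phi x|^2 \le 1 \}}{\covol \cL}.
\]
\end{lemma}

\begin{proof}
By differencing and Poisson summation, the left hand side is at most
\[
\sum_{x \in \cL} \Bigl| \sum_{u \in \cL+\mu} w(u+x) \overline{w(u)} e(\ip{\Phi x}{u}) \Bigr|
\le \frac1{\covol \cL} \sum_{x \in \cL} \sum_{y \in \cL^*} |\phi(x, y - \Phi x)|,
\]
where $\phi(x,y) = \int w(u+x) \overline{w(u)} e(-\ip yu) \d u$. This is a Schwartz function, so \eqref{schwartz} applies.
\end{proof}

Let $d,k \ge 1$, and let $F$ be a Euclidean space, possibly zero. Consider the orthogonal sum $\cV = \bR^{d \times k} \oplus \bR^{d \times k} \oplus F$. For $r>0$ and a real symmetric $k \times k$ matrix $\Theta$, define a linear map of $\cV$ by
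\[
g(r,\Theta)(x,y,v) = (x/r, \, r(y - x\Theta), \, v).
\]
For a lattice $\Delta \subset \cV$, put
\[
h(r,\Theta) = h_\Delta(r,\Theta) = r^{-dk} H(g(r,\Theta)\Delta).
\]
One checks that $g(rs, \Theta + \Phi/r^2) = g(s,\Phi) g(r,\Theta)$, so
\begin{equation} \label{cocycle}
h_\Delta(rs, \Theta + \Phi/r^2) = r^{-dk} h_{g(r,\Theta)\Delta}(s,\Phi).
\end{equation}
The next lemma says that $h$ is essentially decreasing in $r$, and that its large values repel one another.

\begin{lemma} \label{repel}
Let $r>0$ and $u \ge 1$. If $\|\Theta' - \Theta\| \le r^{-2}$ then
\begin{equation} \label{mono}
h(ru,\Theta') \ll h(r,\Theta).
\end{equation}
If $\|\Theta' - \Theta\| = r^{-2}$ then
\begin{equation} \label{rep}
h(ru,\Theta) h(ru,\Theta') \ll u^{-2d} h(r/u,\Theta)^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cocycle} we may suppose that $r=1$ and $\Theta = 0$. The preimage of the unit ball under $g(u,\Theta')$ lies in the region $|x| \le u$, $|y - x\Theta'| \le 1$, $|v| \le 1$. This region is covered by $O(u^{dk})$ unit balls, which gives \eqref{mono}.

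For \eqref{rep}, an orthogonal change of variables allows us to take $\Theta'$ diagonal, with entries $t_i \in [-1,1]$ and $|t_1|=1$. Write $x_i$ and $y_i$ for the columns of $x$ and $y$. Define three bodies by $|v| \le 1$ together with the following conditions for all $i$:
\begin{align*}
\cK_0 &: \quad |x_i| \le 1/u, \quad |y_i| \le u, \\
\cK_1 &: \quad |x_i| \le u, \quad |y_i| \le 1/u, \\
\cK_2 &: \quad |x_i| \le u, \quad |y_i - t_i x_i| \le 1/u.
\end{align*}
The body $\cK_1 + \cK_2$ is covered by $O(u^{2dk})$ translates of $\cK_0$. On $\cK_1 \cap \cK_2$ we have $|x_1| \le 2/u$, so this body is covered by $O(u^{2d(k-1)})$ translates of $\cK_0$. Now \eqref{submod} gives
\[
H(g(u,0)\Delta) H(g(u,\Theta')\Delta) \ll u^{4dk-2d} H(g(1/u,0)\Delta)^2,
\]
which is \eqref{rep}.
\end{proof}

\section{Mean values of heights}
\label{MV}

We keep the notation of \S \ref{prelim}, and put
\[
\lambda = k(k+1), \qquad \theta = (k+1)/d.
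\]
Thus $dk\theta = \lambda$, and a ball of symmetric matrices of radius $r^{-2}$ has measure proportional to $r^{-\lambda}$. We first consider a single subspace of $\cV$, giving the exterior powers of $\cV$ their natural Euclidean norms.

\begin{lemma} \label{linear}
Let $w$ be a nonzero decomposable element of an exterior power of $\cV$. Then
\[
\sup_{R \ge 1} \int_{\|\Theta\| \le 2} |g(R,\Theta) w|^{-\theta} \d \Theta < \infty.
\]
\end{lemma}

\begin{proof}
Splitting $x$ and $y$ into rows exhibits $\cV$ as the orthogonal sum of $F$ and $d$ copies of $\bR^{2k}$. The map $g = g(R,\Theta)$ fixes $F$ pointwise, and acts on each copy by the same matrix, which preserves the standard symplectic form $\Omega$. Take a basis of the subspace attached to $w$ that is in block echelon form with respect to this decomposition. Expanding $w$ in terms of this basis, we see that one of its multihomogeneous components is a tensor product $w_0 \otimes w_1 \otimes \cdots \otimes w_d$ of nonzero decomposable vectors, with $w_0$ in the exterior algebra of $F$. The spaces of components are orthogonal and $g$-invariant, so
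\[
|gw| \ge |w_0| \cdot |gw_1| \cdots |gw_d|.
\]
By H\"older's inequality, it therefore suffices to show that
\begin{equation} \label{onecopy}
\int_{\|\Theta\| \le 2} |g(R,\Theta) w|^{-k-1} \d \Theta \ll_w 1
\end{equation}
when $w$ is attached to a subspace $W$ of $\bR^{2k}$.

Write $w = w' \wedge v_1 \wedge \cdots \wedge v_{2a}$, where $w'$ is attached to the radical $W'$ of $\Omega$ on $W$. The form induced by $\Omega$ on $gW/gW'$ has norm at most $1$ in the quotient metric. Hence
\[
|gw| \ge |gw'| \cdot |\det (\Omega(v_i,v_j))|^{1/2} \gg_w |gw'|.
\]
We may thus suppose that $W$ is isotropic, of dimension $j$ with $1 \le j \le k$, and that $|w| = 1$.

The group $\mathrm U(k)$ of orthogonal symplectic matrices acts transitively on the manifold of isotropic $j$-planes. The tangent space at $W$ is an extension of $\mathrm{Sym}^2 W^*$ by $\mathrm{Hom}(W, W^\Omega/W)$, where $W^\Omega$ is the symplectic complement. A symplectic matrix $g$ multiplies volume on $W$ by $|gw|$ and preserves symplectic volume on $W^\Omega/W$. Its Jacobian at $W$, for the $\mathrm U(k)$-invariant measure, is therefore $|gw|^{-(j+1) - (2k-2j)}$. Integrating the Jacobian gives the Poisson kernel identity
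\begin{equation} \label{poisson}
\int_{\mathrm U(k)} |g(R,0) O w|^{-(2k-j+1)} \d O = 1,
\end{equation}
where $\d O$ is Haar probability measure.

Let $L_\Theta$ be the Lagrangian subspace $y = x\Theta$, and let $O \in \mathrm U(k)$ carry $L_\Theta$ to $L_0$. For $\|\Theta\| \le 2$, $R \ge 1$ and $v \in \bR^{2k}$, we have
\[
|g(R,\Theta)v|^2 \asymp R^{-2}|v|^2 + R^2 \, \mathrm{dist}(v, L_\Theta)^2 \asymp |g(R,0)Ov|^2.
\]
So $|g(R,\Theta)w| \asymp |g(R,0)Ow|$. Since $\Theta \mapsto L_\Theta$ is a chart on the manifold of Lagrangian subspaces, the integral in \eqref{onecopy} is $\ll \int_{\mathrm U(k)} |g(R,0)Ow|^{-k-1} \d O$. As $k+1 \le 2k-j+1$, this last integral is at most $1$, by \eqref{poisson} and H\"older's inequality.
\end{proof}

\begin{lemma} \label{lossy}
Let $\eps > 0$. For all $R \ge r > 0$ and all $\Theta_0$, we have
\[
R^\lambda \int_{\|\Theta - \Theta_0\| \le r^{-2}} h(R,\Theta)^\theta \d \Theta \ll_\eps (R/r)^\eps h(r,\Theta_0)^\theta.
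\]
\end{lemma}

\begin{proof}
By \eqref{cocycle}, it suffices to show that
\begin{equation} \label{lossygoal}
\int_{\|\Theta\| \le 1} H(g(R,\Theta)\Delta)^\theta \d \Theta \ll_\eps R^\eps H(\Delta)^\theta \qquad (R \ge 1).
\end{equation}
Let $D = \dim \cV$, and let $c$ be the measure of the ball $\|\Theta\| \le 1$. Given unit decomposable vectors $w_j \in \wedge^j \cV$ for $0 \le j \le D$, Lemma \ref{linear} provides $r \ge 2$ such that
\begin{equation} \label{step}
\sum_{j=0}^D \int_{\|\Theta\| \le 2} |g(r,\Theta) w_j|^{-\theta} \d \Theta < c r^\eps.
\end{equation}
This is an open condition on $(w_0, \ldots, w_D)$, so by compactness we can always take $r$ from a fixed finite set $\cR$. Let $Q \ge 1$ bound the norms of all exterior powers of $g(r,\Theta)^{\pm 1}$ for $r \in \cR$ and $\|\Theta\| \le 2$, and put $\tau = Q^{-2}/2$. For a subgroup $\Gamma$ of rank $j$ in $\Delta$, put
\[
\psi(\Gamma) = \tau^{j(D-j)} / \covol \Gamma,
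\]
and let $\Psi(\Delta)$ be the maximum of $\psi(\Gamma)$. The maximum is attained at a primitive subgroup, and $\Psi \asymp_\eps H$ by \eqref{mink}.

Call a primitive subgroup $\Gamma$ \emph{large} if $\psi(\Gamma) \ge Q^{-2} \Psi(\Delta)$. If $\Gamma \ne \Gamma'$ are primitive of rank $j$, then their intersection and sum have ranks $j-i$ and $j+i$ for some $i \ge 1$, and \eqref{covol} gives
\[
\psi(\Gamma)\psi(\Gamma') \le \tau^{2i^2} \psi(\Gamma \cap \Gamma') \psi(\Gamma + \Gamma') < Q^{-4} \Psi(\Delta)^2.
\]
So there is at most one large subgroup of each rank $j$. Let $w_j$ be attached to it, or be arbitrary if there is none, and choose $r \in \cR$ satisfying \eqref{step}. When $\|\Theta\| \le 2$, the choice of $Q$ ensures that $\Psi(g(r,\Theta)\Delta)$ is attained at the image of a large subgroup. Hence
\begin{equation} \label{contract}
\int_{\|\Theta\| \le 2} \Psi(g(r,\Theta)\Delta)^\theta \d \Theta \le c r^\eps \Psi(\Delta)^\theta.
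\end{equation}

Put $I(R,\Delta) = \int_{\|\Theta\| \le 1} \Psi(g(R,\Theta)\Delta)^\theta \d \Theta$. There is a constant $C$ such that
\begin{equation} \label{induct}
I(R,\Delta) \le C R^\eps \Psi(\Delta)^\theta
\end{equation}
for all $\Delta$ whenever $1 \le R \le \max \cR$. For larger $R$ we have
\[
c \, I(R,\Delta) \le \int_{\|\Phi\| \le 1} \int_{\|\Theta\| \le 2} \Psi(g(R,\Theta + \Phi/r^2)\Delta)^\theta \d \Theta \d \Phi
= \int_{\|\Theta\| \le 2} I(R/r, g(r,\Theta)\Delta) \d \Theta.
\]
By \eqref{contract} and induction on $\lfloor \log_2 R \rfloor$, the bound \eqref{induct} holds for all $R \ge 1$. This gives \eqref{lossygoal}.
\end{proof}

Above the exponent $\theta$, repulsion allows us to dispense with $\eps$.

\begin{lemma} \label{mean}
Let $\gamma > (k+1)/d$. For all $R \ge r > 0$ and all $\Theta_0$, we have
\[
R^\lambda \int_{\|\Theta - \Theta_0\| \le r^{-2}} h(R,\Theta)^\gamma \d \Theta \ll h(r,\Theta_0)^\gamma.
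\]
\end{lemma}

\begin{proof}
Again we may take $r=1$ and $\Theta_0 = 0$. Write $H = H(\Delta)$. For $0 < \delta \le 1$, let $\cE$ be the set of $\Theta$ with $\|\Theta\| \le 1$ and $h(R,\Theta) \ge \delta H$. Put $U = C\delta^{-1/d}$, where $C$ is a large constant. We claim that
\begin{equation} \label{level}
R^\lambda \int_\cE h(R,\Theta)^\theta \d \Theta \ll_\eps U^{2\eps} H^\theta.
\end{equation}
If $R \le U^2$ then this follows from Lemma \ref{lossy}, so suppose that $R > U^2$.

If two points $\Theta, \Theta'$ of $\cE$ were at distance $s^{-2}$ with $U \le s \le R/U$, then Lemma \ref{repel} would give
\[
\delta^2 H^2 \ll h(sU,\Theta) h(sU,\Theta') \ll U^{-2d} h(s/U,\Theta)^2 \ll U^{-2d} H^2,
\]
which is false when $C$ is large. Choose a maximal set of points $\Theta_i \in \cE$ whose mutual distances exceed $U^{-2}$. Every point of $\cE$ is within $U^{-2}$ of some $\Theta_i$, and therefore within $(U/R)^2$ of it. Lemma \ref{lossy} now gives
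\[
R^\lambda \int_\cE h(R,\Theta)^\theta \d \Theta \ll U^\eps \sum_i h(R/U, \Theta_i)^\theta.
\]
The balls of radius $U^{-2}/2$ about the $\Theta_i$ are disjoint, and each meets the unit ball in a set of measure $\gg U^{-\lambda}$. On the $i$th ball we have $h(R/U,\Theta_i) \ll h(U,\Theta)$, by \eqref{mono}. A second use of Lemma \ref{lossy} shows that
\[
\sum_i h(R/U,\Theta_i)^\theta \ll U^\lambda \int_{\|\Theta\| \le 1} h(U,\Theta)^\theta \d \Theta \ll U^\eps H^\theta,
\]
and \eqref{level} follows.

Since $h(R,\Theta) \ll H$ on the unit ball, a dyadic decomposition gives
\[
R^\lambda \int_{\|\Theta\| \le 1} h(R,\Theta)^\gamma \d \Theta \ll H^\gamma \sum_{i \ge 0} 2^{-i(\gamma - \theta - 2\eps/d)}.
\]
The series converges if $\eps$ is small.
\end{proof}

The following lemma is the only place where irrationality is used. Put
\[
\omega(\Theta) = (1+\|\Theta\|)^{-\lambda},
\]
which is integrable since the space of symmetric matrices has dimension $\lambda/2$.

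\begin{lemma} \label{minor}
Let $A$ be nondegenerate and irrational. Take $d = n$, $F = 0$ and $\Delta = A\bZ^{n \times k} \oplus \bZ^{n \times k}$, and let $\gamma > (k+1)/n$. Then
\[
P^\lambda \int_{\|\Theta\| \ge LP^{-2}} h(P,\Theta)^\gamma \omega(\Theta) \d \Theta
\]
is bounded for $P \ge 1$ and $L \ge 0$, and tends to zero as $\min(P,L) \to \infty$.
\end{lemma}

\begin{proof}
We have $h(1,\Theta_0) \ll 1$ uniformly in $\Theta_0$, since there are $O(1)$ choices for $x$ and then $O(1)$ for $y$. By Lemma \ref{mean}, the integral of $P^\lambda h(P,\Theta)^\gamma$ over any ball of radius $1$ is $O(1)$. This proves boundedness, and shows that the range $\|\Theta\| > T$ contributes $o(1)$ as $T \to \infty$, uniformly in $P$. The same bounds hold with a slightly smaller exponent than $\gamma$. It therefore suffices to prove, for fixed $T$, that $h(P,\Theta) \to 0$ uniformly for $LP^{-2} \le \|\Theta\| \le T$.

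Suppose instead that $h(P,\Theta) \gg 1$ along a sequence with $P \to \infty$, $P^2\|\Theta\| \to \infty$ and $\Theta \to \Theta_*$. Assume first that $\Theta_* = 0$, and write $\|\Theta\| = r^{-2}$. Then $u = \min(r,P/r) \to \infty$. As $h(s,0) \asymp 1$ for $s \ge 1$, Lemma \ref{repel} gives
\[
h(P,\Theta) \ll h(ru,0) h(ru,\Theta) \ll u^{-2n},
\]
a contradiction.

Hence $\Theta_* \ne 0$. By \eqref{mono} we have $h(r,\Theta_*) \gg 1$ uniformly for $r \ge 1$. So there are $\gg r^{nk}$ integral matrices $X$, with $|X| \ll r$, such that $AX\Theta_*$ is within $1/r$ of an integral matrix. The coefficients of the linear map $X \mapsto AX\Theta_*$ are the products of an entry of $A$ and an entry of $\Theta_*$. Since $A$ is irrational, one of these coefficients, say $\xi$, is irrational. By equidistribution, only $o(r)$ integers $x \ll r$ place $\xi x$ within $1/r$ of a given point modulo one, uniformly in that point. Fixing all entries of $X$ but the relevant one, we find only $o(r^{nk})$ matrices, which is again a contradiction.
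\end{proof}

\section{Slabs}
\label{slabs}

Throughout this section and the next, $A$ is positive definite and $n \ge 4m+1$. Put $\Lambda = A^{1/2}\bZ^n$, so that $A[X]$ is the Gram matrix of $m$ vectors of $\Lambda$ for the standard inner product.

Let $q$ be a positive definite quadratic form on $\bR^n$, and let $q^*$ be the form with the inverse matrix. Write
\[
\nu = (\det q \cdot \det A)^{-1/2}, \qquad \bE_x \, \phi(x) = \nu^{-1} \sum_{x \in \Lambda} e^{-\pi q(x)} \phi(x),
\]
and put $\rho(\xi) = \bE_x \, e(\ip x\xi)$. Poisson summation gives
\begin{equation} \label{rho}
\rho(\xi) = \sum_{y \in \Lambda^*} e^{-\pi q^*(y-\xi)}.
\end{equation}
Thus $0 < \rho(\xi) \le \rho(0)$ and $\rho(0) \ge 1$. Moreover, $\rho(0) \ll 1$ if $q^* \ge 1$ on $\Lambda^* \setminus \{0\}$. For $\alpha \in \bR$, define
\[
h_q(\alpha) = \bE_x \bE_u \, e(\alpha \ip xu) = \bE_x \, \rho(\alpha x),
\]
so that $0 < h_q(\alpha) \le h_q(0) = \rho(0)^2$. By \eqref{schwartz} and \eqref{rho},
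\begin{equation} \label{count}
h_q(\alpha) \asymp \nu^{-1} \# \{ (x,y) \in \Lambda \times \Lambda^* : q(x) + q^*(y - \alpha x) \le 1 \}.
\end{equation}
In particular, comparable forms $q$ give comparable functions $h_q$. Finally, put
\begin{equation} \label{fdef}
f_\alpha(\xi) = \frac{\bE_u \, \rho(\alpha u + \xi)}{h_q(\alpha)} = \frac{\bE_x \, \rho(\alpha x) e(\ip x\xi)}{h_q(\alpha)}.
\end{equation}
The first expression shows that $f_\alpha > 0$. The second shows that $f_\alpha$ is a convex combination of characters, so $f_\alpha \le 1$. These functions measure the effect of cutting by a slab.

\begin{lemma} \label{oneslab}
Let $z \in \bR^n$, and put $\tilde q(x) = q(x) + \ip xz^2$. Then
\[
h_{\tilde q}(\alpha)^{1/2} \le (1+q^*(z))^{1/2} h_q(\alpha)^{1/2} \int_\bR e^{-\pi \beta^2} f_\alpha(\beta z)^{1/2} \d \beta.
\]
\end{lemma}

\begin{proof}
We have $\det \tilde q = (1+q^*(z)) \det q$. Writing the Gaussians $e^{-\pi \ip xz^2}$ and $e^{-\pi \ip uz^2}$ as Fourier integrals gives
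\[
h_{\tilde q}(\alpha) = (1+q^*(z)) \iint e^{-\pi \beta^2 - \pi \beta'^2} \,
\bE_x \bE_u \, e(\alpha \ip xu + \beta \ip xz + \beta' \ip uz) \d \beta \d \beta'.
\]
If we sum over $x$ first, we see that the double sum has modulus at most $h_q(\alpha) f_\alpha(\beta z)$. If we sum over $u$ first, we obtain the bound $h_q(\alpha) f_\alpha(\beta' z)$. The geometric mean of these bounds gives the result.
\end{proof}

Let $0 \le j \le m-1$. A \emph{frame} is a tuple $\bz = (z_1, \ldots, z_j)$ of vectors in $\bR^n$ whose Gram matrix has no eigenvalue less than $1$. Let $E$ be the orthogonal complement of these vectors, and identify it isometrically with $\bR^d$, where $d = n-j$. Write $x = x' + x''$ with $x' \in E$ and $x'' \in E^\perp$. For $R \ge 1$, put
\[
\iota(x) = (x'/R, \ip x{z_1}, \ldots, \ip x{z_j}), \qquad q_{\bz,R}(x) = |\iota(x)|^2.
\]
Since $\sum_i \ip x{z_i}^2 \ge |x''|^2$, we have
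\begin{equation} \label{compare}
q_{\bz,R}(x) \asymp R^{-2} |x|^2 + \sum_{i \le j} \ip x{z_i}^2, \qquad q^*_{\bz,R}(\xi) \ll R^2 |\xi|^2.
\end{equation}
Write $h_{\bz,R}$ for the corresponding function $h_q$. Put $l = m-j$ and $\omega(\alpha) = (1+|\alpha|)^{-2}$. We shall keep track of the quantities
\[
J_L(\bz,R) = R^2 \int_{|\alpha| \ge LR^{-2}} h_{\bz,R}(\alpha)^{1/(2l)} \omega(\alpha) \d \alpha \qquad (L \ge 0)
\]
and
\[
M(\bz,R) = \min \Bigl( R, \min_{0 \ne y \in \Lambda^*} q^*_{\bz,R}(y)^{1/2} \Bigr).
\]
The first controls the minor arcs and the second the major arc. Note that the exponent $1/(2l)$ depends on the length of the frame, and that $M(\bz,R)$ is nondecreasing in $R$.

If $|\alpha| \le R^{-2}$ then \eqref{compare} gives $q^*_{\bz,R}(\alpha x) \ll q_{\bz,R}(x)$, so $h_{\bz,R}(\alpha) \gg h_{\bz,R}(0)$ by \eqref{count}. Hence
\begin{equation} \label{Jlower}
1 \le \rho(0) \ll J_0(\bz,R)^l,
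\end{equation}
where $\rho$ is formed with $q_{\bz,R}$. We now show that the scale may be increased freely.

\begin{lemma} \label{scale}
Let $\bz$ be a frame, and let $R \ge r \ge 1$. Then $J_0(\bz,R) \ll J_0(\bz,r)$. Further, suppose that $L, L' \ge 1$ and that
\[
u = \min \bigl( \sqrt L, \, M(\bz,r)/\sqrt{L'} \bigr)
\]
is at least $1$. Then
\[
J_L(\bz,R) \ll J_{L'}(\bz,r) + L' u^{-c},
\]
where $c>0$ depends only on $n$ and $m$.
\end{lemma}

\begin{proof}
Let $q_1(x'') = \sum_i \ip{x''}{z_i}^2$, a form on $E^\perp$ satisfying $q_1^* \le q_1$. Fix $\alpha_0 \in \bR$. For $s \ge 1$ and $|\alpha - \alpha_0| \le 1$, the quantity $q_{\bz,s}(x) + q^*_{\bz,s}(y - \alpha x)$ is comparable to
\[
s^{-2}|x'|^2 + s^2 |y' - \alpha x'|^2 + q_1(x'') + q_1^*(y'' - \alpha_0 x'').
\]
Use the last two terms to make $F = E^\perp \oplus E^\perp$ a Euclidean space, and regard $\Delta = \Lambda \oplus \Lambda^*$ as a lattice in $E \oplus E \oplus F$. We are now in the setting of \S \ref{prelim}, with $k=1$. The number $\nu$ attached to $q_{\bz,s}$ is $s^d \nu_1$, where $\nu_1$ does not depend on $s$. So \eqref{count} gives
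\begin{equation} \label{dictionary}
h_{\bz,s}(\alpha) \asymp \nu_1^{-1} h_\Delta(s,\alpha) \qquad (s \ge 1, \ |\alpha - \alpha_0| \le 1).
\end{equation}
For any $\gamma > 2/d$, Lemma \ref{mean} therefore yields
\begin{equation} \label{local}
R^2 \int_{|\alpha - \alpha_0| \le r^{-2}} h_{\bz,R}(\alpha)^\gamma \d \alpha \ll h_{\bz,r}(\alpha_0)^\gamma.
\end{equation}
Since $d = n-j > 4l$, we may take $\gamma = 1/(2l)$. Multiplying by $r^2 \omega(\alpha_0)$ and integrating over $|\alpha_0| \ge L' r^{-2}$ gives
\[
R^2 \int_{|\alpha| \ge L' r^{-2}} h_{\bz,R}(\alpha)^{1/(2l)} \omega(\alpha) \d \alpha \ll J_{L'}(\bz,r).
\]
This holds for every $L' \ge 0$, and the case $L' = 0$ is the first assertion.

It remains to treat the range $LR^{-2} \le |\alpha| \le L' r^{-2}$. Write $|\alpha| = s^{-2}$ and $M = M(\bz,r)$, noting that $M \ge 1$. Then $su \le R$ and $s/u \ge r/M \ge 1$. It follows that $q^*_{\bz,s/u} \ge M^{-2} q^*_{\bz,r} \ge 1$ on $\Lambda^* \setminus \{0\}$, so $h_{\bz,s/u}(0) \ll 1$. Also $h_{\bz,su}(0) \ge 1$. By Lemma \ref{repel} and \eqref{dictionary} with $\alpha_0=0$, we obtain
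\[
h_{\bz,R}(\alpha) \ll h_{\bz,su}(0) h_{\bz,su}(\alpha) \ll u^{-2d}.
\]
Now fix $\gamma$ with $2/d < \gamma < 1/(2l)$. As $h_{\bz,r} \ll 1$, the bound \eqref{local} shows that the integral of $R^2 h_{\bz,R}^\gamma$ over our range is $O(L')$. The range therefore contributes $O(L' u^{-c})$ to $J_L(\bz,R)$, with $c = 2d(1/(2l) - \gamma)$.
\end{proof}

\section{A uniform asymptotic formula}
\label{AF}

We are ready to prove Theorem \ref{uniform}. Fix a sequence of reduced positive definite matrices $B$ with $b_{11} \to \infty$. All limits are taken along this sequence. For $1 \le j \le m$, let $B_j$ be the upper left $j \times j$ block of $B$, and put
\[
R_j = b_{jj}^{1/2}, \qquad D_j = \det B_j, \qquad V_j = V(B_j),
\]
where $V(B_j)$ is defined with $j$ in place of $m$. Let $\cZ_j$ be the set of $\bz \in \Lambda^j$ whose Gram matrix $G$ satisfies $|G - B_j|_\infty < \eta$. Let $\cZ_0$ consist of the empty tuple, and put $D_0 = V_0 = 1$. Denote by $\mu_j$ the counting measure on $\cZ_j$ divided by $V_j$. Our goal is to show that $\mu_m(\cZ_m) \to 1$.

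By \eqref{reduced}, the positive definite matrix $(b_{ij}/(R_iR_j))$ has determinant $\gg 1$. Its diagonal entries equal $1$, so its eigenvalues, and those of its principal submatrices, have order $1$. Altering the entries of $B_j$ by $O(1)$ therefore multiplies its determinant by $1+o(1)$, and leaves its least eigenvalue $\gg b_{11}$. In particular, we may suppose that the elements of $\cZ_j$ are frames for $j < m$.

For the next two lemmas, fix $j \le m-1$ and $\bz \in \cZ_j$. Put
\[
R = R_{j+1}, \qquad q = q_{\bz,R}, \qquad h = h_q, \qquad J_L = J_L(\bz,R), \qquad M = M(\bz,R),
\]
and recall that $d = n-j$ and $l = m-j$. Let $\sigma = \sigma_\bz$ be the measure giving mass $V_j/V_{j+1}$ to each $z$ with $(\bz,z) \in \cZ_{j+1}$, and write $|\sigma|$ for its total mass. Then $\mu_{j+1}$ is obtained by integrating $\sigma_\bz$ against $\mu_j$.

Let $x_0$ be the vector in the span of $\bz$ with $\ip{x_0}{z_i} = b_{i,j+1}$ for $i \le j$, and put $s = 1 - |x_0|^2/R^2$. By the formula for a bordered determinant, $R^2 s \sim D_{j+1}/D_j$, so $1 \ll s \le 1$. Moreover $\nu \sim R^d (D_j \det A)^{-1/2}$. It follows that
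\begin{equation} \label{ratio}
V_{j+1}/V_j \sim (2\eta)^{j+1} c_d s^{d/2-1} \nu R^{-2} \asymp \nu R^{-2},
\end{equation}
uniformly in $\bz$.

\begin{lemma} \label{major}
Let $\eps > 0$ and $L \ge 1$. If $M$ and $b_{11}$ are sufficiently large in terms of $\eps$ and $L$, then
\[
\bigl| |\sigma| - 1 \bigr| \le \eps + O_\eps(J_L + L^{-1}).
\]
\end{lemma}

\begin{proof}
Let $K \ge 0$ be smooth and compactly supported on $\bR$. Write $K(t) = \int \psi(\alpha) e(\alpha t/2) \d \alpha$, so that $\psi$ is a Schwartz function with $\psi(0) = \frac12 \int K$. Fix a smooth, compactly supported $w \ge 0$ on $\bR^d$ that equals $1$ on the ball of radius $2$, and put $W(v,t_1, \ldots, t_j) = w(v) K(t_1) \cdots K(t_j)$. For large $R$ we have
\begin{equation} \label{smoothcount}
\sum_{z \in \Lambda} K(|z|^2 - R^2) \prod_{i \le j} K(\ip z{z_i} - b_{i,j+1}) = \nu \int_\bR \psi(\alpha) S(\alpha) \d \alpha,
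\end{equation}
where
\[
S(\alpha) = \nu^{-1} \sum_{z \in \Lambda} W(\iota(z-x_0)) e(\alpha(|z|^2 - R^2)/2).
\]
The lattice $\iota\Lambda$ has covolume $1/\nu$. Applying Lemma \ref{weyl} to it, and recalling \eqref{count}, gives $S(\alpha) \ll h(\alpha)^{1/2}$. Since $M \ge 1$ we have $h \ll 1$, so $S(\alpha) \ll h(\alpha)^{1/(2l)}$. The range $|\alpha| \ge LR^{-2}$ thus contributes $O_K(\nu R^{-2} J_L)$ to \eqref{smoothcount}.

Now let $\alpha = \tau/R^2$ with $|\tau| \le L$. In the sum defining $S(\alpha)$ we have $|z'' - x_0| \ll 1$, so
\[
(|z|^2 - R^2)/R^2 = |z'/R|^2 - s + O(1/R).
\]
The nonzero vectors of $(\iota \Lambda)^*$ have length at least $M$. As $M \to \infty$, Poisson summation therefore gives
\[
S(\tau/R^2) = \Bigl( \int K \Bigr)^j I(\tau) e(-\tau s/2) + o(1), \qquad I(\tau) = \int_{\bR^d} w(v) e(\tau |v|^2/2) \d v,
\]
uniformly for $|\tau| \le L$. We have $I(\tau) \ll (1+|\tau|)^{-d/2}$ and $d \ge 5$. By Fourier inversion, $\frac12 \int_\bR I(\tau) e(-\tau s/2) \d \tau$ is the density at $s$ of the image of $w(v) \d v$ under $v \mapsto |v|^2$, which is $c_d s^{d/2-1}$. Hence \eqref{smoothcount} equals
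\[
\nu R^{-2} \Bigl( \Bigl( \int K \Bigr)^{j+1} c_d s^{d/2-1} + O_K(J_L + L^{-1}) + o(1) \Bigr).
\]
We apply this to a majorant and a minorant of the indicator function of $(-\eta,\eta)$ whose integrals are close to $2\eta$, and compare with \eqref{ratio}.
\end{proof}

The next lemma shows that most extensions $(\bz,z)$ inherit the good behaviour of $\bz$.

\begin{lemma} \label{cut}
We have
\begin{equation} \label{mass}
|\sigma| \ll J_0^l.
\end{equation}
Suppose further that $l \ge 2$. Then for every $L \ge 0$ we have
\begin{equation} \label{inherit}
\int J_L((\bz,z),R)^{2(l-1)^2} \d \sigma(z) \ll J_0^{3l-2} J_L^{2(l-1)^2}.
\end{equation}
If also $T \ge 1$ and $M \ge C(L+T)$, where $C$ is a large constant, then
\begin{equation} \label{dual}
\sigma \{ z : M((\bz,z),R) \le T \} \ll_T J_0^l J_L.
\end{equation}
\end{lemma}

\begin{proof}
We begin by showing that, for all real $\alpha$ and $\beta$,
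\begin{equation} \label{shell}
\int f_\alpha(\beta z) \d \sigma(z) \ll J_0^l \, (h(\beta)/h(\alpha))^{1-1/l}.
\end{equation}
Write $\bE'_z \, \phi(z) = \nu^{-1} \sum_{z \in \Lambda} e^{-\pi q(z-x_0)} \phi(z)$. On the support of $\sigma$, both $q(z-x_0)$ and $|z|^2 - R^2$ are bounded. By \eqref{ratio} and the positivity of $f_\alpha$, the left hand side of \eqref{shell} is
\begin{equation} \label{shell2}
\ll R^2 \, \bE'_z \, f_\alpha(\beta z) e^{-\pi (|z|^2-R^2)^2/4} \le R^2 \int_\bR e^{-\pi t^2} |Y(t)| \d t,
\end{equation}
where $Y(t) = \bE'_z \, f_\alpha(\beta z) e(t|z|^2/2)$.

We estimate $Y(t)$ in two ways. Lemma \ref{weyl} is uniform in the linear phase, and $f_\alpha$ is a convex combination of characters, so $Y(t) \ll h(t)^{1/2}$. On the other hand, Poisson summation gives $|\bE'_z \, e(\ip \xi z)| \le \rho(\xi)$. By positivity and \eqref{fdef}, it follows that
\[
|Y(t)| \le Y(0) \le \frac{\bE_x \, \rho(\alpha x) \rho(\beta x)}{h(\alpha)} \le \rho(0) \frac{h(\beta)}{h(\alpha)}.
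\]
Interpolating between the two estimates gives
\[
Y(t) \ll h(t)^{1/(2l)} \bigl( \rho(0) h(\beta)/h(\alpha) \bigr)^{1-1/l}.
\]
We insert this into \eqref{shell2} and use \eqref{Jlower} to obtain \eqref{shell}. The case $\alpha = \beta = 0$ is \eqref{mass}.

Now let $l \ge 2$. For the rest of the proof, write $\|\cdot\|_p$ for the $L^p$ norm in $z$ with respect to the measure $J_0^{-l} \sigma$. Since $f_\alpha^{l-1} \le f_\alpha$, the bound \eqref{shell} gives
\[
\| f_\alpha(\beta z)^{1/2} \|_{2l-2} \ll (h(\beta)/h(\alpha))^{1/(2l)}.
\]
Put $h_z = h_{(\bz,z),R}$. By \eqref{compare}, the form $q_{(\bz,z),R}$ is comparable to $\tilde q(x) = q(x) + \ip xz^2$, and $q^*(z) \ll R^4$. Lemma \ref{oneslab} and Minkowski's integral inequality now give
\[
\| h_z(\alpha)^{1/2} \|_{2l-2} \ll R^2 h(\alpha)^{1/2} \int_\bR e^{-\pi \beta^2} \Bigl( \frac{h(\beta)}{h(\alpha)} \Bigr)^{1/(2l)} \d \beta \ll J_0 \, h(\alpha)^{(l-1)/(2l)}.
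\]
Raising both sides to the power $1/(l-1)$, we obtain
\[
\| h_z(\alpha)^{1/(2l-2)} \|_{2(l-1)^2} \ll J_0^{1/(l-1)} h(\alpha)^{1/(2l)}.
\]
Here $1/(2l-2)$ is the exponent in the definition of $J_L((\bz,z),R)$. We multiply by $R^2 \omega(\alpha)$, integrate over $|\alpha| \ge LR^{-2}$, and use Minkowski's inequality once more. The outcome is
\[
\| J_L((\bz,z),R) \|_{2(l-1)^2} \ll J_0^{1/(l-1)} J_L,
\]
which is equivalent to \eqref{inherit}.

Finally, suppose that $M \ge C(L+T)$ and $M((\bz,z),R) \le T$. As $R \ge M > T$, some nonzero $y \in \Lambda^*$ satisfies $\tilde q^*(y) \ll T^2$. Since
\[
\tilde q^*(y) = \min_{\beta \in \bR} \bigl( q^*(y - \beta z) + \beta^2 \bigr)
\]
and $q^*(z) \ll R^4$, there is an interval of $\beta$, of length $R^{-2}$, on which $\beta \ll T$ and $q^*(y - \beta z) \ll T^2$. On this interval we have
\[
M \le q^*(y)^{1/2} \ll T + R^2 |\beta|,
\]
so $|\beta| \ge LR^{-2}$. We also have $f_0(\beta z) = \rho(\beta z)/\rho(0) \gg_T 1$ there, by \eqref{rho} and because $M \ge 1$. Consequently
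\[
R^2 \int_{|\beta| \ge LR^{-2}} f_0(\beta z) \omega(\beta) \d \beta \gg_T 1.
\]
Now $h(\beta) \le h(0)$, $h(0) \ge 1$ and $1 - 1/l \ge 1/(2l)$, so \eqref{shell} gives
\[
\int f_0(\beta z) \d \sigma(z) \ll J_0^l \, h(\beta)^{1/(2l)}.
\]
The bound \eqref{dual} follows from Markov's inequality.
\end{proof}

We now put the steps together. Let $0 \le j \le m-1$ and $l = m-j$, and let $R \ge 1$ depend on $B$. Call the pair $(j,R)$ \emph{regular} if the following hold, convergence in measure being with respect to $\mu_j$.
\begin{enumerate}
\item[(i)] The integral $\int J_0(\bz,R)^{2l^2} \d \mu_j(\bz)$ is bounded.
\item[(ii)] We have $M(\bz,R) \to \infty$ in measure.
\item[(iii)] We have $J_L(\bz,R) \to 0$ in measure whenever $L = L(B) \to \infty$.
\end{enumerate}
We show by induction that $\mu_j(\cZ_j) \to 1$ for $j \le m$, and that $(j,R_{j+1})$ is regular for $j \le m-1$.

When $j=0$ we have $\mu_0(\cZ_0) = 1$ and $M(\bz,R_1) \gg R_1$. Since $\Lambda^* = A^{-1/2}\bZ^n$, it follows from \eqref{count} that $h_{\bz,R_1}(\alpha)$ is comparable to the function $h(R_1,\alpha)$ in the case $k=1$ of Lemma \ref{minor}. That lemma gives (i) and (iii), because $1/(2m) > 2/n$.

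Suppose that $\mu_j(\cZ_j) \to 1$ and that $(j,R_{j+1})$ is regular. For each fixed $\eps$, we may apply Lemma \ref{major} with $L \to \infty$ sufficiently slowly. By (ii) and (iii), we find that $|\sigma_\bz| \to 1$ in measure. By \eqref{Jlower}, \eqref{mass} and (i), the function $|\sigma_\bz|$ is bounded in $L^2(\mu_j)$, and is therefore uniformly integrable. Hence
\[
\mu_{j+1}(\cZ_{j+1}) = \int |\sigma_\bz| \d \mu_j(\bz) \to 1.
\]
For the same reason, a subset of $\cZ_{j+1}$ has $\mu_{j+1}$-measure $o(1)$ provided that the $\sigma_\bz$-measure of its fibre above $\bz$ tends to zero in measure.

Assume now that $j \le m-2$. We claim that $(j+1,R_{j+1})$ is regular. When $L=0$, the right hand side of \eqref{inherit} is $J_0^{2l^2-l} \ll J_0^{2l^2}$, which gives (i). When $L \to \infty$, the right hand sides of \eqref{inherit} and \eqref{dual} tend to zero in measure. The former gives (iii). The latter gives (ii), since for fixed $T$ and slowly growing $L$ the condition $M \ge C(L+T)$ fails only on a set of measure $o(1)$. This proves the claim.

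It remains to pass from $R_{j+1}$ to $R_{j+2}$. Property (ii) persists because $M$ is nondecreasing in the scale, and (i) persists by the first part of Lemma \ref{scale}. Given $L \to \infty$, we may use (ii) to choose $L' \to \infty$ so slowly that the term $L' u^{-c}$ in Lemma \ref{scale} tends to zero in measure. The second part of that lemma then gives (iii). Thus $(j+1,R_{j+2})$ is regular, and the induction is complete.

The case $j=m$ says that $N(B)/V(B) \to 1$. As the sequence was arbitrary, Theorems \ref{uniform} and \ref{exist} follow.

\section{Vectors of comparable length}
\label{comparable}

Here we establish Theorems \ref{general} and \ref{balanced}, treating all of the columns at once. Let $A$ and $w$ be as in Theorem \ref{general}. For symmetric $m \times m$ matrices $\Theta$, put
\[
S(\Theta) = \sum_{X \in \bZ^{n \times m}} w(X/P) e\bigl(\tfrac12 \tr (\Theta A[X])\bigr), \qquad
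I(\Theta) = \int_{\bR^{n \times m}} w(X) e\bigl(\tfrac12 \tr (\Theta A[X])\bigr) \d X.
\]
Let $h$ be as in Lemma \ref{minor}, with $k=m$. Applying Lemma \ref{weyl} to the lattice $P^{-1}\bZ^{n \times m}$ and the symmetric map $X \mapsto P^2 AX\Theta$ gives
\begin{equation} \label{Sbound}
S(\Theta) \ll P^{nm} h(P,\Theta)^{1/2}.
\end{equation}

Normalise $\d \Theta$ to be dual to $\prod_{i \le j} \d b_{ij}$ under the pairing $e(\frac12 \tr (\Theta B))$. Let $K$ be a smooth, compactly supported function of $B$ with $\int K \ne 0$, and write
\[
K(B) = \int \psi(\Theta) e\bigl(\tfrac12 \tr(\Theta B)\bigr) \d \Theta.
\]
Then $\psi$ is a Schwartz function with $\psi(0) = \int K$. The substitution $\Theta = \Phi/P^2$ gives
\begin{equation} \label{DH}
\sum_X w(X/P) K(A[X]-B) = P^{m(n-m-1)} \int F_P(\Phi) e\bigl(-\tfrac12 \tr(\Phi B)/P^2\bigr) \d \Phi,
\end{equation}
where $F_P(\Phi) = P^{-nm} \psi(\Phi/P^2) S(\Phi/P^2)$.

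Since $P^{-nm}S(\Phi/P^2)$ is a Riemann sum, we have $F_P \to \psi(0) I$ uniformly on compact sets. The hypothesis $n \ge 2m+3$ says that $1/2 > (m+1)/n$. By \eqref{Sbound} and Lemma \ref{minor}, the integral of $|F_P|$ is therefore bounded, and the part with $\|\Phi\| \ge L$ tends to zero as $\min(P,L) \to \infty$. Fatou's lemma shows that $I$ is integrable, and it follows that $F_P \to \psi(0) I$ in $L^1$.

The function $I$ is the Fourier transform of the image of $w(X) \d X$ under $X \mapsto A[X]$. This measure consequently has a bounded continuous density $\varrho$, given by Fourier inversion. So \eqref{DH} equals
\[
\Bigl( \varrho(B/P^2) \int K + o(1) \Bigr) P^{m(n-m-1)},
\]
uniformly in $B$. We obtain Theorem \ref{general} by approximating the indicator function of the box $|B|_\infty < \eta$ from above and below.

Now let $A$ be positive definite. The image of Lebesgue measure under $X \mapsto A[X]$ has density $(2\eta)^{-m(m+1)/2} V(B)$ on positive definite matrices $B$; this is the classical calculation behind the Wishart distribution (see \cite[\S 2.1]{Mui1982}). Choose $w$ to equal $1$ wherever $\|A[X]\| \le 2$. If the eigenvalues of $B$ lie in $[T,CT]$, put $P^2 = CT$. For large $T$ the sum in Theorem \ref{general} is then $N(B)$, and the main term is $V(B)$. Since $V(B) \gg_C P^{m(n-m-1)}$, this proves Theorem \ref{balanced}.

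\section{Too few variables}
\label{few}

We finish with Theorem \ref{sharp}, so let $n = 2m+2$. For a positive integer $L$, let $\cG_L$ be the set of positive definite $A$ for which there exist $T \ge L$, and $B$ with eigenvalues in $[T,2T]$, such that $N(B) > L \, V(B)$. The inequality \eqref{main} is strict, so $\cG_L$ is open. We shall show that it contains every rational positive definite matrix. The matrices that are not irrational lie on countably many lines, so Baire's theorem will then provide an irrational $A$ lying in every $\cG_L$, as required.

Let $A = A_1/a$, where $A_1$ is integral and positive definite, and $a$ is a positive integer. Let $p \equiv 1 \pmod{8 \det A_1}$ be prime. Then $(-1)^{n/2} \det A_1$ is a nonzero square modulo $p$, so $A_1$ is a sum of $m+1$ hyperbolic planes modulo $p$. For $p \nmid t$, the mean of $e(tA_1[x]/p)$ over $x$ modulo $p$ is therefore $p^{-m-1}$. By diagonalising a symmetric matrix $\Theta$ modulo $p$, we deduce that the mean of $e(\tr(\Theta A_1[X])/p)$ over $X$ modulo $p$ is $p^{-(m+1) \rank \Theta}$. By orthogonality, the proportion of $X$ with $A_1[X] \equiv 0 \pmod p$ is $p^{-m(m+1)/2} \chi_p$, where
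\[
\chi_p = \sum_\Theta p^{-(m+1) \rank \Theta} \ge 1 + \frac{p^m-1}{p^{m+1}} \ge 1 + \frac1{2p}.
\]
Here we used that there are $p^m-1$ symmetric matrices of rank one. Let $Q$ be a product of distinct primes of this kind, and put $\chi = \prod_{p \mid Q} \chi_p$. By Dirichlet's theorem the reciprocals of these primes have divergent sum, so we can make $\chi$ as large as we please.

Fix a nonempty open box $\cU$ of symmetric matrices whose eigenvalues lie in $(1,2)$. In what follows, $C_1, C_2, C_3$ are positive constants that do not depend on $Q$ or $P$. As $P \to \infty$, the number of integral $X$ with
\[
A_1[X] \in P^2 \cU, \qquad A_1[X] \equiv 0 \pmod Q
\]
is asymptotic to $C_1 \chi Q^{-m(m+1)/2} P^{nm}$. The number of integral matrices in $P^2 \cU$ that are divisible by $Q$ is asymptotic to $C_2 Q^{-m(m+1)/2} P^{m(m+1)}$. For large $P$, one of these matrices, say $B'$, therefore equals $A_1[X]$ for at least $\frac12 (C_1/C_2) \chi P^{m(n-m-1)}$ integral $X$.

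Put $B = B'/a$ and $T = P^2/a$. Each of these $X$ satisfies \eqref{main}, while $V(B) \le C_3 P^{m(n-m-1)}$. Taking first $\chi$ and then $P$ to be large shows that $A \in \cG_L$. This establishes Theorem \ref{sharp}.

\end{document}
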